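\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\HH{\mathbb{H}}
\newcommand\fg{\mathfrak{g}}
\newcommand\sC{\mathscr{C}}
\newcommand\sD{\mathscr{D}}
\newcommand\sE{\mathscr{E}}
\newcommand\sH{\mathscr{H}}
\newcommand\sK{\mathscr{K}}
\newcommand\sO{\mathscr{O}}
\newcommand\sU{\mathscr{U}}
\newcommand\bq{\mathbf{q}}
\newcommand\bt{\mathbf{t}}
\newcommand\bx{\mathbf{x}}
\newcommand\eps{\varepsilon}
\newcommand\SU{\operatorname{SU}}
\newcommand\SO{\operatorname{SO}}
\newcommand\U{\operatorname{U}}
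\newcommand\ad{\operatorname{ad}}
\newcommand\dist{\operatorname{dist}}
\newcommand\step[2]{\smallskip\noindent\textbf{Step #1} (#2).\ }

\begin{document}

\title[Energy gap and obstructed instantons]{Energy gap for Yang-Mills connections over four-dimensional manifolds: Obstructed instantons and a counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Feehan's $L^2$ energy gap for Yang-Mills connections over closed four-dimensional manifolds from good Riemannian metrics to a class of metrics that admit obstructed instantons. We then show that the gap is false for general smooth metrics. If $b_1(X)=0$ and $b^+(X)>0$, then for every large $k$, and for every $k\geq1$ when $b^+(X)=1$, there is a smooth metric on $X$ for which the $\SU(2)$-bundle of charge $k$ carries non-minimal Yang-Mills connections with energies converging to the topological minimum. In particular, the critical values of the Yang-Mills energy need not be discrete.
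\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article asks when the non-minimal critical values of the Yang-Mills energy over a closed four-dimensional manifold stay away from the minimum allowed by the topology of the bundle. Feehan \cite{Fe1} proved that they do if all the relevant instantons are unobstructed. We show that obstructions on the given bundle are harmless, and that for $\SU(2)$ and $\SO(3)$ so are obstructions on bundles of smaller charge that obey a pointwise inequality. We then construct smooth metrics with no gap at all. Hence the hypothesis on the metric can be weakened but cannot be removed.

We fix notation in Section \ref{ss:notation}, discuss earlier work in Section \ref{ss:history}, state our results in Section \ref{ss:main}, and describe the proofs in Section \ref{ss:outline}.

\subsection{Ground states and obstruction spaces}\label{ss:notation}
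Throughout, $X$ is a closed, connected, oriented, smooth four-dimensional manifold and $G$ is a compact, connected, simple Lie group. Metrics are $C^\infty$, and we write $\|\cdot\|_p$ for $L^p$ norms. A principal $G$-bundle $P$ over $X$ is determined by a class $\eta(P)\in H^2(X;\pi_1(G))$ and its Pontrjagin degree $\kappa(P)$, which is $c_2(P)$ when $G=\SU(2)$. By the Chern-Weil formula, the energy of a connection $A$ with respect to a metric $g$ is
\begin{equation}\label{eq:CW}
\sE_g(A):=\tfrac12\|F_A\|_2^2=\|F_A^+\|_2^2+c_G\,\kappa(P),
\end{equation}
where $c_G>0$. The critical points of $\sE_g$, the \emph{Yang-Mills connections}, are the solutions of $d_AF_A^+=0$. An \emph{instanton} is a solution of $F_A^+=0$, and its \emph{obstruction space} is
\[
H_A^2:=\{v\in\Omega^+(X;\ad P):d_Av=0\}\cong\operatorname{Coker}d_A^+.
\]
We write $\sH_g$ for the space of closed self-dual real two-forms, which has dimension $b^+(X)$.

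\begin{defn}[Energy gap]
The pair $(P,g)$ \emph{has an energy gap} if there is a constant $\eps>0$ such that every smooth Yang-Mills connection $A$ on $P$ with $\|F_A^+\|_2<\eps$ is an instanton.
\end{defn}

\subsection{Earlier results on the gap}\label{ss:history}
Following an $L^\infty$ gap theorem of Bourguignon and Lawson \cite{BL}, Min-Oo \cite{MO} and Parker \cite{Pa} established the gap when the scalar curvature dominates the self-dual Weyl curvature. Gursky, Kelleher, and Streets \cite{GKS} found a sharp, conformally invariant version. Feehan \cite[Theorem 1]{Fe1} proved the gap for \emph{good} metrics, those for which $H_A^2=0$ for every instanton on every bundle $P'$ with $\eta(P')=\eta(P)$. He treated bundles with flat connections for all metrics in \cite{Fe2}. Huang \cite{Hu1,Hu2} studied K\"ahler surfaces with positive scalar curvature or generic K\"ahler metrics. See \cite{DW} for parabolic versions.

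When $b^+(X)>0$, no metric is good for $\SU(2)$, because the product connection has obstruction space $\sH_g\otimes\fg$. The natural conjecture is that every pair $(P,g)$ nevertheless has a gap. This statement, and the stronger one that the critical values of $\sE_g$ are discrete, were announced for all smooth metrics in the preprint \cite[Theorem 1 and Corollary 2]{Fe3}. The question has continued to be regarded as open: Waldron and Yin \cite{WY} describe discreteness as a well-known open problem, and prove it at low energies over the round sphere. Obstructions to the bubbling of Yang-Mills connections are derived in \cite{Yin,WY,Ga}.

\subsection{Main results}\label{ss:main}

\begin{defn}[Lower bundles and dominated forms]
A $G$-bundle $P'$ is \emph{lower} than $P$ if $\eta(P')=\eta(P)$ and $0\leq\kappa(P')<\kappa(P)$. A form $v\in\Omega^+(X;\ad P')$ is \emph{dominated} at $x\in X$ if, for some orthonormal basis $e_1,e_2,e_3$ of $\Lambda_x^+$,
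\begin{equation}\label{eq:dom}
v(x)=\sum_\alpha e_\alpha\otimes v^\alpha\qquad\text{with}\qquad|v^1|>|v^2|+|v^3|.
\end{equation}
\end{defn}

\begin{mainthm}[Energy gap in the presence of obstructed instantons]\label{thm:gap}
Let $P$ be a principal $G$-bundle over $(X,g)$. Suppose that one of the following holds:
\begin{enumerate}
\item $H_A^2=0$ for every instanton $A$ on a bundle lower than $P$; or
\item $G=\SU(2)$ or $\SO(3)$, and for every instanton $A$ on a bundle lower than $P$, every non-zero element of $H_A^2$ is dominated at every point of $X$.
\end{enumerate}
Then $(P,g)$ has an energy gap.
\end{mainthm}

Good metrics satisfy (1), so Theorem \ref{thm:gap} contains \cite[Theorem 1]{Fe1}. Here are some cases that it adds.

\begin{maincor}[Energy gap over simply-connected manifolds with $b^+\leq1$]\label{cor:gap}
Let $X$ be simply connected.
\begin{enumerate}
\item If $b^+(X)=0$ and $P$ is the $\SU(n)$-bundle with $c_2(P)=1$, then $(P,g)$ has an energy gap for every metric $g$.
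\item Let $b^+(X)=1$, and let $\sU$ be the open set of metrics for which a generator of $\sH_g$ has no zeros; it is non-empty if $X$ is symplectic. If $P$ is an $\SU(2)$-bundle, then $(P,g)$ has an energy gap for generic $g\in\sU$, and for every $g\in\sU$ when $c_2(P)=1$.
\end{enumerate}
\end{maincor}

Our second theorem disproves the conjecture.

\begin{mainthm}[Failure of the energy gap]\label{thm:counter}
Suppose that $b_1(X)=0$ and $b^+(X)>0$. There is an integer $k_0\geq1$, equal to $1$ if $b^+(X)=1$, such that the following holds for every $\SU(2)$-bundle $P$ with $c_2(P)\geq k_0$. There are a $C^\infty$ metric $g$ on $X$ and smooth Yang-Mills connections $A_n$ on $P$ with
\[
F_{A_n}^+\not\equiv0\quad\text{for all }n,\qquad\|F_{A_n}^+\|_\infty\to0\quad\text{as }n\to\infty.
\]
\end{mainthm}

\begin{maincor}[Accumulation of critical values]\label{cor:spectrum}
For $X$ as in Theorem \ref{thm:counter} and any $G$, there are a smooth metric $g$ and a $G$-bundle over $X$ for which the critical values of $\sE_g$ accumulate, from above, at the topological minimum.
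\end{maincor}

In particular, Theorem 1 and Corollary 2 of \cite{Fe3} do not hold as stated.

\begin{rmk}[Sharpness]
Let $X$ be simply connected with $b^+(X)=1$, for example $\mathbb{CP}^2$ or $S^2\times S^2$, and let $P$ be the $\SU(2)$-bundle with $c_2(P)=1$. For every metric, the obstruction forms on the only lower bundle are $\omega\otimes\xi$, with $\omega\in\sH_g$ and $\xi\in\fg$. They satisfy \eqref{eq:dom} with $\geq$ in place of $>$. By Theorem \ref{thm:counter}, the strict inequality in Theorem \ref{thm:gap} cannot be replaced by the weak one.
\end{rmk}

\begin{rmk}[What is not settled here]
We do not decide whether the gap can fail when $b^+(X)=0$, or whether it holds on all bundles for generic or for real analytic metrics. For harmonic spheres, smooth targets with non-discrete energies are known \cite{LW}, and discreteness is conjectured for analytic targets; see \cite{Ru}. Those examples need no bubbling. Ours must bubble, because $\sE_g$ is an analytic function of the connection.
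\end{rmk}

\subsection{Outline}\label{ss:outline}
Section \ref{sec:gap} proves Theorem \ref{thm:gap} by a maximum principle. The rest of the article proves Theorem \ref{thm:counter}, and the idea is easiest to see when $b^+(X)=c_2(P)=1$. Attach an instanton of scale $\sqrt s$ to the product connection at a point $x$. The harmonic part of the self-dual curvature is then, up to a constant and a rotation, $s\,\omega(x)+s^2h+o(s^2)$, where $\omega$ spans $\sH_g$ and $h$ is a non-local quantity. If $\omega$ has a degenerate zero at which $h\neq0$, an arbitrarily small change of metric arranges $\omega(x)=-2\tau h$ there. The energy then has a non-minimal critical point near $s=\tau$, and this persists under further small changes. We repeat the procedure infinitely often along a line of degenerate zeros.

Section \ref{sec:green} isolates the required non-degeneracy condition. Section \ref{sec:glue} shows that it yields Yang-Mills connections, using two lemmas proved in Appendix \ref{app}. Section \ref{sec:exist} constructs metrics that satisfy the condition, and Section \ref{sec:iterate} carries out the iteration.

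The gluing method and the term $s\,\omega(x)$ are due to Taubes \cite{TaInd} and Donaldson \cite{Do}. Finite-dimensional reductions of the energy near bubbling configurations go back to Taubes \cite{TaFr}. We vary conformal structures in the manner of Freed and Uhlenbeck \cite{FU}, and we use the circle-invariant self-dual forms that appear in Honda's work \cite{Ho}.

\section{Obstruction forms and the energy gap}\label{sec:gap}

We use two known results. The first is Uhlenbeck compactness \cite{U1,U2,Se}, \cite[Proposition 4.4]{TaPath}. A sequence of Yang-Mills connections $A_i$ on $P$ with bounded energy has a subsequence that converges smoothly, modulo gauge, away from a finite set $\Sigma$. The limit is a smooth Yang-Mills connection $A_\infty$ on a bundle $P_\infty$ over $X$ with $\eta(P_\infty)=\eta(P)$, and as measures
\begin{equation}\label{eq:uhl}
|F_{A_i}|^2\rightharpoonup|F_{A_\infty}|^2+\sum_{x\in\Sigma}m_x\delta_x,\qquad m_x>0.
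\end{equation}
The second is a consequence of the {\L}ojasiewicz-Simon gradient inequality \cite{FM}: every Yang-Mills connection sufficiently $C^\infty$-close to a given smooth one has the same energy. It is used in the same way in \cite{Fe2}.

\begin{lem}[An $L^\infty$ estimate for the self-dual curvature]\label{lem:sup}
If $A$ is Yang-Mills and $\|F_A^+\|_2$ is small, depending on $g$ and $G$, then $\|F_A^+\|_\infty\leq C\|F_A^+\|_2$.
\end{lem}

\begin{proof}
The Weitzenb\"ock formula gives
\begin{equation}\label{eq:weitz}
|\nabla_A^*\nabla_AF_A^+|\leq C(1+|F_A^+|)|F_A^+|.
\end{equation}
By Kato's inequality, $u=|F_A^+|$ satisfies $(d^*d+1)u\leq C(u+u^2)$ weakly. The inverse of $d^*d+1$ preserves positivity and is bounded from $L^{8/5}$ to $L^8$ and from $L^4$ to $L^\infty$. Thus $\|u\|_8\leq C\|u\|_2+C\|u\|_2\|u\|_8$, and the last term can be absorbed. Then $\|u\|_\infty\leq C(\|u\|_4+\|u\|_8^2)\leq C\|u\|_2$.
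\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Suppose that $A_i$ are Yang-Mills connections on $P$ with $0<\|F_{A_i}^+\|_2\to0$, and pass to an Uhlenbeck limit $A_\infty$. This is an instanton.

\step1{The limiting obstruction form}
If $\Sigma$ were empty, then $\sE_g(A_i)=\sE_g(A_\infty)$ for large $i$, contradicting \eqref{eq:CW}. So $\Sigma\neq\varnothing$, and $P_\infty$ is lower than $P$ by \eqref{eq:CW} and \eqref{eq:uhl}. Put $v_i=F_{A_i}^+/\|F_{A_i}^+\|_2$. By Lemma \ref{lem:sup} and \eqref{eq:weitz},
\begin{equation}\label{eq:vi}
d_{A_i}v_i=0,\qquad|v_i|+|\nabla_{A_i}^*\nabla_{A_i}v_i|\leq C.
\end{equation}
A subsequence converges smoothly away from $\Sigma$ to a bounded form $v$ with $\|v\|_2=1$ and $d_{A_\infty}v=0$. Being bounded, $v$ solves this overdetermined elliptic system weakly across $\Sigma$, so it is smooth. Hence $H^2_{A_\infty}\neq0$, which proves the theorem in case (1).

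\step2{A maximum principle}
In case (2), fix $x\in\Sigma$. Extend the basis in \eqref{eq:dom} to a local orthonormal frame of $\Lambda^+$, and write $v_i=\sum e_\alpha\otimes v_i^\alpha$. Choose $t_\alpha>|v^\alpha(x)|$ for $\alpha=2,3$ with $t_2+t_3<|v^1(x)|$, and put $p_\alpha=|v^1(x)|/t_\alpha$. Then $1/p_2+1/p_3<1$. Define
\[
u_i=p_2|v_i^2|^2+p_3|v_i^3|^2-|v_i^1|^2,\qquad D_i=p_2|\nabla v_i^2|^2+p_3|\nabla v_i^3|^2,
\]
where $\nabla=\nabla_{A_i}$. The corresponding function $u$ for $v$ has $u(x)<0$.

Exterior multiplication of one-forms by $e_\alpha$ is an isometry, up to a factor independent of $\alpha$. So $d_{A_i}v_i=0$ gives $|\nabla v_i^1|\leq|\nabla v_i^2|+|\nabla v_i^3|+C$. By the Cauchy-Schwarz inequality, $|\nabla v_i^1|^2\leq(1-\delta)D_i+C$ for some $\delta>0$. By \eqref{eq:vi}, we also have $|\nabla^*\nabla v_i^\alpha|\leq C(1+\sqrt{D_i})$. Therefore
\[
\tfrac12d^*du_i\leq C(1+\sqrt{D_i})-D_i+|\nabla v_i^1|^2\leq C
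\]
on a fixed neighborhood of $x$. For a small ball $B$ of radius $\rho$ about $x$, it follows that $\sup_Bu_i\leq\sup_{\partial B}u_i+C\rho^2$. Fix $\rho$ so small that $\bar B\cap\Sigma=\{x\}$ and $u+C\rho^2<0$ on $\bar B$. Then $u_i<0$ on $\bar B$ for large $i$, so neither $v_i^1$ nor $v^1$ has a zero there.

\step3{No energy concentrates at $x$}
Trivialize $\ad P$ and $\ad P_\infty$ over $\bar B$ by oriented orthonormal frames whose first vectors are $v_i^1/|v_i^1|$ and $v^1/|v^1|$. Over $\partial B$ the two bundles are identified and $v_i^1\to v^1$. So for large $i$ the transition map $\partial B\to\SO(3)$ is homotopic to a map into $\SO(2)$, and is null-homotopic. We may therefore change the frames over $\bar B$ so that the connection forms converge smoothly along $\partial B$. Stokes' theorem for the Chern-Simons form gives
\[
\int_B\bigl(|F_{A_i}^-|^2-|F_{A_i}^+|^2\bigr)\longrightarrow\int_B|F_{A_\infty}|^2.
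\]
Since $\|F_{A_i}^+\|_2\to0$, this contradicts $m_x>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
An instanton with $c_2=0$ is flat, so it is the product connection and $H_A^2=\sH_g\otimes\fg$. This space is zero in case (1). In case (2), its non-zero elements $\omega\otimes\xi$ are dominated everywhere. When $b^+(X)>0$ and $g$ is generic, every $\SU(2)$ instanton with $c_2>0$ is irreducible and has $H_A^2=0$ \cite{FU}, \cite[Corollaries 4.3.15 and 4.3.18]{DK}. Now apply Theorem \ref{thm:gap}.
\end{proof}

\section{Green forms and admissible configurations}\label{sec:green}

From now on $b_1(X)=0$, $b^+(X)>0$, and $G=\SU(2)$. We identify $\fg$ with $\operatorname{Im}\HH$ and use the orthonormal basis $(\bt_1,\bt_2,\bt_3)=(-\mathbf i,-\mathbf j,-\mathbf k)$, so that $[\bt_1,\bt_2]=-2\bt_3$. Indices $\alpha$ are read modulo $3$.

We record three standard facts. First, exact forms satisfy $\|d\gamma\|_2^2=2\|d^\pm\gamma\|_2^2$. So by Hodge theory, each self-dual form $\theta$ can be written as
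\begin{equation}\label{eq:hodge}
\theta=\Pi\theta+d^+\gamma,\qquad\|\gamma\|_4\leq C\|\theta\|_2,
\end{equation}
where $\Pi$ is the projection onto $\sH_g$. Taking $\gamma$ coclosed for a fixed reference metric makes $C$ uniform over any family of uniformly equivalent metrics. Second, each anti-self-dual form $\theta$ is the anti-self-dual part of a closed form, which depends linearly on $\theta$, has $L^2$ norm at most $\sqrt2\|\theta\|_2$, and obeys elliptic estimates. Third, a closed self-dual form that vanishes on an open set vanishes identically \cite{AKS}.

\subsection{Green forms}
On $\RR^4$, let $e_1=dx^0\wedge dx^1+dx^2\wedge dx^3$, and define $e_2,e_3$ by permuting $1,2,3$ cyclically. We write $\sigma\cdot\sigma'$ and $\sigma\times\sigma'$ for the products on $\Lambda^+$ that make this an oriented orthonormal basis. For $\sigma\in\Lambda^+$, set
\[
\varpi_\sigma=|x|^{-4}\iota_x\sigma,
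\]
where $\iota_x$ is contraction with the radial vector field. Direct calculation shows that the forms $d\varpi_{e_\alpha}$ are a frame for $\Lambda^-$ over $\RR^4\setminus\{0\}$, and that for any smooth self-dual form $\omega'$,
\begin{equation}\label{eq:residue}
\lim_{\epsilon\to0}\int_{|x|=\epsilon}\omega'\wedge\varpi_\sigma=2\pi^2\,\sigma\cdot\omega'(0).
\end{equation}

Let $\bq=(q_1,\dots,q_k)$ be distinct points of $X$, with disjoint oriented charts in which $g$ is Euclidean. Let $\phi_j$ be a cutoff function supported in the $j$-th chart and equal to one near $q_j$. Given $\sigma=(\sigma_j)\in(\Lambda^+)^k$, a \emph{Green form} is a one-form
\[
a_\sigma=\sum_j\phi_j\,\varpi_{\sigma_j}(\cdot-q_j)+\tilde a,\qquad\tilde a\text{ smooth on }X,
\]
such that $d^+a_\sigma$ agrees away from $\bq$ with an element of $\sH_g$. It exists by \eqref{eq:hodge} and is unique up to exact forms. By \eqref{eq:residue} and Stokes' theorem,
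\begin{equation}\label{eq:theta}
\int_X\omega'\wedge d^+a_\sigma=-2\pi^2\sum_j\sigma_j\cdot\omega'(q_j),\qquad\omega'\in\sH_g.
\end{equation}

\begin{defn}[Configurations]
A \emph{configuration} $(g,\omega,\bq)$ consists of $g$ and $\bq$ as above and a non-zero form $\omega\in\sH_g$ that is $O(|x-q_j|^3)$ at each $q_j$. We require that the only elements of $\sH_g$ vanishing at every $q_j$ be the multiples of $\omega$. The \emph{data} of the configuration are the subspace
\[
W=\{\sigma\in(\Lambda^+)^k:d^+a_\sigma=0\text{ away from }\bq\},
\]
which has codimension $b^+(X)-1$, and the alternating form
\[
J(\sigma,\sigma')=\frac1{\pi^2}\int_X\omega\wedge a_\sigma\wedge a_{\sigma'},\qquad\sigma,\sigma'\in W.
\]
\end{defn}

The integrand is $O(|x-q_j|^{-3})$, so the integral converges. It does not depend on the choice of Green forms, because $\omega\wedge a_\sigma$ is bounded and is closed away from $\bq$ when $\sigma\in W$.

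\subsection{Admissibility}
Let $\sC\subset(\Lambda^+)^3$ be the four-dimensional cone of triples $\sigma=(\sigma^1,\sigma^2,\sigma^3)$ that equal $s>0$ times an oriented orthonormal basis. For $\sigma\in\sC$ and $e\in\Lambda^+$, put
\[
\sigma(e)=\sum_\alpha(\sigma^\alpha\cdot e)\,\bt_\alpha\in\fg.
\]
For $\sigma=(\sigma_j)\in\sC^k$ we write $\sigma^\alpha=(\sigma^\alpha_j)_j$. Thus $\sC^k$ and $W^3$ both lie in $((\Lambda^+)^k)^3$.

\begin{defn}[Admissible data]\label{def:adm}
The data $(W,J)$, and any configuration having these data, are \emph{admissible} if there are $l_j\in\Lambda^+$, closed self-dual forms $\beta_j$ on $\RR^4$ with homogeneous quadratic coefficients, and a compact set $K\subset\sC^k$ with the following properties. Put $N=K\cap W^3$ and
\[
\Psi(\sigma)=\sum_j\sigma_j(l_j)+\sum_\alpha J(\sigma^{\alpha+1},\sigma^{\alpha+2})\,\bt_\alpha,\qquad\sigma\in N.
\]
\begin{enumerate}
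\item $N$ is non-empty, and $\sC^k$ is transverse to $W^3$ at each point of $N$.
\item The maximum of $|\Psi|$ over $N$ is attained only at interior points of $K$.
\item For $\sigma\in N$ and each $j$, the quadratic form $y\mapsto\langle\Psi(\sigma),\sigma_j(\beta_j(y))\rangle$ on $\RR^4$ is non-degenerate. In particular, $\Psi\neq0$ on $N$.
\end{enumerate}
\end{defn}

\begin{rmk}[Stability]\label{rmk:open}
Extend $\Psi$ continuously to $K$. By compactness and transversality, (1)--(3) persist, with the same $K$ and $\beta_j$, when $W$ is moved slightly and $\Psi$ is changed slightly in $C^0(K)$. So admissibility is an open condition on $(W,J)$. It is also unaffected by multiplying $J$ by a positive constant.
\end{rmk}

\section{Yang-Mills connections near an admissible configuration}\label{sec:glue}

\subsection{Approximate solutions}\label{ss:approx}
For $\sigma\in\sC$, write $\varpi_\sigma=\sum\varpi_{\sigma^\alpha}\bt_\alpha$. The standard instanton of charge one and scale $\sqrt s$ is given in its singular gauge by
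\[
B_\sigma=\frac{|x|^2}{s+|x|^2}\,\varpi_\sigma.
\]

Let $g_\tau$, for $0\leq\tau<\tau_0$, be a smooth family of metrics that are Euclidean in fixed charts about $q_1,\dots,q_k$. We identify the spaces $\sH_{g_\tau}$ with one space $\sH$ using a smooth family of orthonormal bases. Put $\lambda=\sqrt\tau$, and let $r$ be the distance to $\{q_1,\dots,q_k\}$. Fix a relatively compact open set $Z\subset(\RR^4)^k\times\sC^k$. For $z=(y,\sigma)\in Z$, put $x_j=q_j+\lambda y_j$ and $\bx=(x_j)$, and let
\[
a=\sum_\alpha a_{\sigma^\alpha}\bt_\alpha=\sum_j\phi_j\,\varpi_{\sigma_j}(\cdot-x_j)+\tilde a,\qquad\Theta=d^+a\in\sH\otimes\fg,
\]
be the Green form for $g_\tau$ with poles at $\bx$. We choose $\tilde a$ to depend smoothly on $(\bx,\sigma,\tau)$ and, by adding exact forms, to vanish at each $q_j$.

Fix $L$ with $|y_j|<L/2$ on $Z$. Let $\chi$ be a fixed cutoff function of $r/\lambda$ that is zero for $r\leq L\lambda$ and one for $r\geq2L\lambda$. Define
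\[
A_z=\sum_j\phi_j\,B_{\tau\sigma_j}(\cdot-x_j)+\tau\chi\tilde a.
\]
After removal of the singularities at $\bx$, this is a smooth connection on a bundle with $c_2=k$ that is trivialized over $\{r\geq L\lambda\}$. To differentiate in $z$, we identify the bundles for nearby $z$ by isomorphisms that respect this trivialization and, for $r\leq L\lambda$, do not depend on $\tau$ in the variables $(x-q_j)/\lambda$. We say that an estimate holds \emph{with derivatives} if each $z$-derivative of the quantity obeys a bound of the same form. Constants are independent of $z$ and of small $\tau$.

\begin{lem}[Self-dual curvature of the approximate solutions]\label{lem:error}
We have $F_{A_z}^+=\tau\chi\Theta+\tau^2E$, where $|E|\leq C(\lambda+r)^{-2}$ with derivatives. As $\tau\to0$, $E$ converges in $L^1$, with derivatives and uniformly in $z$, to
\[
E_0(\sigma)=(a\wedge a)^+-d^+\sum_j\phi_j\,s_j|x-q_j|^{-2}\varpi_{\sigma_j}(\cdot-q_j),
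\]
where $a$ is taken at $\tau=0$ and $\bx=\bq$.
\end{lem}

\begin{proof}
Where $\phi_j=1$, write $B$ for $B_{\tau\sigma_j}(\cdot-x_j)$. There $F_B^+=0$ and $d^+\tilde a=\Theta$, so
\[
\tau^2E=\tau\bigl(d\chi\wedge\tilde a+\chi[B\wedge\tilde a]\bigr)^++\tau^2\chi^2(\tilde a\wedge\tilde a)^+.
\]
We have $|\tilde a|\leq Cr$, and $|B|\leq C\tau r^{-3}$ on the support of $\chi$, both with derivatives. This proves the bound near $q_j$. On compact sets away from $\bq$, the form $E$ is smooth in $(\bx,\sigma,\tau)$ and equals $E_0$ at $(\bq,\sigma,0)$, because
\[
B_{\tau\sigma}=\tau\varpi_\sigma-\tau^2s|x|^{-2}\varpi_\sigma+O(\tau^3).
\]
This gives the bound elsewhere, and dominated convergence gives the limit.
\end{proof}

Put $R(\sigma)=\Pi E_0(\sigma)\in\sH\otimes\fg$. If $(g_0,\omega,\bq)$ is a configuration, the exact term in $E_0$ pairs to zero with $\omega$, since the boundary integral over $\{r=\epsilon\}$ is $O(\epsilon)$. Using $[\bt_1,\bt_2]=-2\bt_3$, we obtain
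\begin{equation}\label{eq:R}
\int_X\omega\wedge R(\sigma)=-2\pi^2\sum_\alpha J(\sigma^{\alpha+1},\sigma^{\alpha+2})\,\bt_\alpha,\qquad\sigma\in\sC^k\cap W^3.
\end{equation}

\subsection{Reduction to finite dimensions}

\begin{prop}[The reduced energy]\label{prop:reduce}
For small $\tau>0$, there is a smooth map $\Phi_\tau:Z\to\sH\otimes\fg$ such that
\begin{equation}\label{eq:Phi}
\Phi_\tau=\tau\Theta+\tau^2R(\sigma)+o(\tau^2)\quad\text{in }C^m(Z),\text{ for every }m,
\end{equation}
and the following holds. For fixed $\tau$ and each metric $g'$ sufficiently $C^0$-close to $g_\tau$, there is a smooth function $f_{g'}$ on $Z$ such that:
\begin{enumerate}
\item $f_{g'}\to|\Phi_\tau|^2$ in $C^2(Z)$ as $g'\to g_\tau$ in $C^0$;
\item if $z$ is a critical point of $f_{g'}$, then the bundle with $c_2=k$ carries a smooth $g'$-Yang-Mills connection $A$ with $\|F_A^{+,g'}\|_2^2=f_{g'}(z)$.
\end{enumerate}
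\end{prop}

\begin{proof}
Put $\epsilon=\tau|\log\tau|$ and $\|\gamma\|_*=\|\nabla_{A_z}\gamma\|_2+\|\gamma\|_4$. Let
\[
\sO=\{\chi v:v\in\sH\otimes\fg\}\subset L^2(X;\Lambda^+\otimes\ad P),
\]
a subspace that does not depend on $z$. Lemma \ref{lem:linear} provides a closed subspace $V_z$ of the $W^{1,2}$ one-forms and operators $I_z:\sO^\perp\to V_z$ and $S_z:\sO^\perp\to\sO$, with $I_z$ an isomorphism, such that
\begin{equation}\label{eq:inverse}
d_{A_z}^+I_z\theta=\theta+S_z\theta,\qquad\|I_z\theta\|_*\leq C\|\theta\|_2,\qquad\|S_z\theta\|_2\leq C\epsilon\|\theta\|_2,
\end{equation}
with derivatives. The self-dual curvature of $A_z+I_z\theta$ is
\[
F(z,\theta)=F_{A_z}^++\theta+S_z\theta+(I_z\theta\wedge I_z\theta)^+.
\]
Write $F=u+w$ with $u\in\sO$ and $w\in\sO^\perp$, and put $Y_\theta\dot\theta=[I_z\theta\wedge I_z\dot\theta]^+$, so that $\|Y_\theta\|\leq C\|\theta\|_2$. The function $\|F(z,\cdot)\|_2^2$ is critical at $\theta$ exactly when
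\begin{equation}\label{eq:EL}
w+S_z^*u+Y_\theta^*(u+w)=0.
\end{equation}
By Lemma \ref{lem:error}, at $\theta=0$ we have $\|u\|_2\leq C\tau$ and $\|w\|_2\leq C\tau\epsilon$, with derivatives. So at $\theta=0$ the left-hand side of \eqref{eq:EL} is $O(\tau\epsilon)$, with derivatives. Its derivative in $\theta$ is $1+O(\tau+\|\theta\|_2)$, and all its derivatives are bounded for $\|\theta\|_2\leq1$. The implicit function theorem gives a unique small solution $\theta(z)$, and $\|\theta(z)\|_2\leq C\tau\epsilon$ with derivatives.

At this solution, \eqref{eq:EL} can be solved for $w$ in the form $w=Tu$, where $\|T\|\leq C\epsilon$ with derivatives. Hence $\|F\|_2=\|\Phi_\tau\|_2$, where
\[
\Phi_\tau:=(1+T^*T)^{1/2}u=\tau\chi\Theta+\tau^2\Pi_{\sO}E+O(\tau\epsilon^2),
\]
with derivatives, and $\Pi_\sO$ is the orthogonal projection onto $\sO$. The map $v\mapsto\chi v$ differs by $O(\tau^2)$ from an isometry $\sH\otimes\fg\cong\sO$. Using that isometry and Lemma \ref{lem:error}, we obtain \eqref{eq:Phi}.

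Now fix $\tau$, keep $A_z$ and $I_z$, and use $g'$ to measure the self-dual curvature of $A_z+I_z\theta$. As $g'\to g_\tau$ in $C^0$, its squared norm converges in every $C^m$ on bounded sets of $(z,\theta)$. So the non-degenerate critical point $\theta(z)$ persists as $\theta_{g'}(z)$, and the critical value $f_{g'}(z)$ satisfies (1).

If $z$ is critical for $f_{g'}$, then Lemma \ref{lem:natural} shows that $A_z+I_z\theta_{g'}(z)$ is a weak Yang-Mills connection of class $W^{1,2}$. In dimension four, such a connection is smooth in local Coulomb gauges \cite{U1,Se}, and the transition functions between these gauges are smooth. The resulting smooth bundle has $c_2=k$ by the Chern-Weil formula. This proves (2).
\end{proof}

\subsection{Critical points of the reduced energy}

\begin{prop}[Persistent non-minimal Yang-Mills connections]\label{prop:critical}
Let $(g,\omega,\bq)$ be an admissible configuration, with $l_j$ and $\beta_j$ as in Definition \ref{def:adm}. Let $g_{\mu,\tau}$ and $\omega_{\mu,\tau}\in\sH_{g_{\mu,\tau}}$ be smooth families that equal $g$ and $\omega$ at $\mu=\tau=0$. Suppose that, in fixed charts about the $q_j$, the metrics are Euclidean and
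\begin{equation}\label{eq:unfold}
\omega_{\mu,\tau}=\tau l_j+\mu\beta_j(x-q_j)+O(|x-q_j|^3).
\end{equation}
Let $\delta>0$. For each small $\mu>0$ and all $\tau>0$ small enough depending on $\mu$ and $\delta$, every metric in some $C^0$-neighborhood of $g_{\mu,\tau}$ admits a smooth Yang-Mills connection with $c_2=k$ and $0<\|F_A^+\|_2<\delta$.
\end{prop}

\begin{proof}
Fix $\mu$ and apply Proposition \ref{prop:reduce} to $g_{\mu,\tau}$, with $Z$ a neighborhood of $\{|y|\leq1\}\times K$. Take $\omega_{\mu,\tau}/\|\omega_{\mu,\tau}\|_2$ as the first basis vector of $\sH$, and split $\Theta=(\Theta_1,\Theta')$ and $R=(R_1,R')$ accordingly. Put $c=2\pi^2/\|\omega_{\mu,0}\|_2$. By \eqref{eq:theta} and \eqref{eq:unfold},
\[
\tau^{-1}\Theta_1+R_1\longrightarrow-c\Bigl(\Psi_\mu(\sigma)+\mu\sum_j\sigma_j(\beta_j(y_j))\Bigr)\quad\text{in }C^m(Z)\text{ as }\tau\to0,
\]
where $\Psi_\mu=\sum\sigma_j(l_j)-R_1/c$. The function $\Psi_\mu$ depends continuously on $\mu$ by dominated convergence, and $\Psi_0=\Psi$ on $N$ by \eqref{eq:R}.

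At $\bx=\bq$ and $\tau=0$, the map $\Theta'$ is linear in $\sigma$ and surjective, with kernel $W_\mu^3$ for a subspace $W_\mu$ close to $W$. By Remark \ref{rmk:open}, conditions (1)--(3) hold for $W_\mu$, $\Psi_\mu$, and $N_\mu=K\cap W_\mu^3$ when $\mu$ is small.

By transversality, we can use coordinates $(n,\Theta')$ on $\sC^k$ near $N_\mu$, where $n$ is a tubular projection onto the manifold $\sC^k\cap W_\mu^3$. These coordinates depend smoothly on $(\bx,\tau)$. Introduce a variable $\nu$ by
\[
\Theta'=\tau(\nu-R'(n)).
\]
For $\tau>0$, the map $(y,n,\nu)\mapsto z$ is a local diffeomorphism, and it converges smoothly to $(y,n)$ as $\tau\to0$. By \eqref{eq:Phi}, $\tau^{-4}|\Phi_\tau|^2$ converges in $C^2$, on a fixed neighborhood of $\{y=0,\ n\in N_\mu,\ \nu=0\}$, to
\[
f(y,n,\nu)=c^2\Bigl|\Psi_\mu(n)+\mu\sum_jn_j(\beta_j(y_j))\Bigr|^2+|\nu|^2.
\]

For each $n\in N_\mu$, condition (3) says that $(y,\nu)=0$ is a non-degenerate critical point of $f(\cdot,n,\cdot)$. So any function $\tilde f$ that is $C^2$-close to $f$ has a nearby critical point in the variables $(y,\nu)$, depending in a $C^1$ manner on $n$. Its critical value is uniformly close to $c^2|\Psi_\mu(n)|^2$. By (2), this value attains its maximum over $N_\mu$ at an interior point of $K$. That point gives a critical point of $\tilde f$, with critical value close to $c^2\max_{N_\mu}|\Psi_\mu|^2>0$. Taking $\tilde f=\tau^{-4}f_{g'}$ completes the proof.
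\end{proof}

\section{Existence of admissible configurations}\label{sec:exist}

If $\omega$ is a two-form with $\omega\wedge\omega>0$, then the metrics that make $\omega$ self-dual are the sections of a bundle with contractible fibers. They can therefore be patched together.

\subsection{A local model with a line of degenerate zeros}
By a theorem of Stern and Lewy \cite[Theorem 1]{Le}, \cite[Section 3]{BH}, there is a homogeneous harmonic polynomial $f$ of degree five on $\RR^3$ such that $0$ is a regular value of $f|_{S^2}$ and $\{f=0\}\cap S^2$ is a single closed curve. By Euler's identity, $df$ vanishes only at the origin. Hence
\[
\omega_f=dx^0\wedge df+*_3df
\]
is a closed self-dual form on $\RR\times\RR^3$, and $|\omega_f|$ is comparable to the fourth power of the distance to the $x^0$-axis. We allow $f$ to be multiplied by a positive constant without changing notation.

\begin{defn}[Local models]
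A \emph{model} is a metric $\hat g$ and a closed $\hat g$-self-dual form $\hat\omega$ on $\RR^4$ that equal the Euclidean metric and $e_1$ outside the unit ball, together with a point $\hat q$ and a chart centered at $\hat q$ in which $\hat g$ is Euclidean and $\hat\omega=\omega_f$.
\end{defn}

\begin{lem}[Existence of a model]\label{lem:plug}
A model exists.
\end{lem}

\begin{proof}
For small $\epsilon$, the flow of $\nabla f/|\nabla f|^2$ for times $|t|\leq\epsilon$ moves the curve $\{f=0\}\cap S^2$ along a cylinder that ends in curves $C_\pm\subset\{f=\pm\epsilon\}$. Radial projection identifies $\{f=\pm\epsilon\}$ with a nodal domain, which is an open disk. So $C_\pm$ bounds a disk $D_\pm$ in that level set. The cylinder and the two disks bound a three-ball $U$ with corners that contains the origin; it is a small deformation of the star-shaped set $\{|f|\leq\epsilon,\ |x|\leq1\}$.

The flow preserves the closed form $*_3df$. This form restricts to area forms on $D_\pm$, of equal total area by Stokes' theorem. By Moser's theorem \cite{Mo}, there are area-preserving diffeomorphisms from $D_\pm$ to a round disk $D\subset\RR^2$ that correspond under the flow near $C_\pm$. Extend them to be constant along flow lines. Together with $f$, they identify a neighborhood of $\partial U$ with a neighborhood of the boundary of $[-\epsilon,\epsilon]\times D$, and they take $(f,*_3df)$ to $(u,dx^2\wedge dx^3)$, where $u$ is the first coordinate. By Smale's theorem \cite{Sm}, this identification extends to a diffeomorphism $U\cong[-\epsilon,\epsilon]\times D$. Multiplying $f$ by a small constant makes this box as small as we wish.

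In polar coordinates $(\rho,t)$ on the $(x^0,x^1)$-plane, we have $e_1=dt\wedge du+dx^2\wedge dx^3$ with $u=\frac18-\frac12\rho^2$. This exhibits $S^1\times[-\epsilon,\epsilon]\times D$ as a subset of the unit ball. On it, replace $e_1$ by $dt\wedge df+*_3df$ to obtain $\hat\omega$. Near its zero set $S^1\times\{0\}$, use the flat product metric on $S^1\times U$. Elsewhere $\hat\omega\wedge\hat\omega>0$, so we may patch to obtain $\hat g$.
\end{proof}

The conformal structure of a model extends to $S^4$, where $b^\pm=0$. So each $\sigma\in\Lambda^+$ has a Green form $\hat a_\sigma$ with pole at $\hat q$ and $d^+\hat a_\sigma=0$. We choose it to be linear in $\sigma$ and to vanish at $\infty\in S^4$. Then $\hat a_\sigma=\bar a_\sigma+O(|x|^{-4})$ at infinity, where the coefficients of $\bar a_\sigma$ are homogeneous of degree $-3$ and $d^+\bar a_\sigma=0$. Define $M\in\operatorname{End}\Lambda^+$ and $h\in\Lambda^+$ by
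\begin{equation}\label{eq:Mh}
2\pi^2\,Me\cdot\sigma=\int_{S^3}e\wedge\bar a_\sigma,\qquad
h\cdot(\sigma\times\sigma')=\frac1{\pi^2}\int_{\RR^4}\hat\omega\wedge\hat a_\sigma\wedge\hat a_{\sigma'}.
\end{equation}
If a closed $\hat g$-self-dual form tends to $e$ at infinity, then its value at $\hat q$ is $Me$, by \eqref{eq:residue} and Stokes' theorem. In particular, $Me_1=0$.

\begin{lem}[Variation of the invariants of a model]\label{lem:vary}
There are $M\neq0$ and a non-empty open set $\mathscr V\subset\Lambda^+\setminus\{0\}$ such that $(M,h)$ are the invariants of a model for every $h\in\mathscr V$.
\end{lem}

\begin{proof}
Write $\hat a^\alpha=\hat a_{e_\alpha}$. Close to $\hat q$, the forms $d\hat a^\alpha$ are a frame for $\Lambda^-$.

Suppose first that $M=0$ for the model of Lemma \ref{lem:plug}. Solving $d^-\gamma=-e_2^-$ on $S^4$ gives a closed self-dual form $\omega'=e_2+d\gamma$ that tends to $e_2$ at infinity. It is not pointwise proportional to $\hat\omega$ on any open set where $\hat\omega\neq0$. Otherwise the factor would be locally constant, and unique continuation would give a contradiction at infinity.

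So there is a ball $D$ near $\hat q$ on which $\hat\omega$ and $\omega'$ are independent and $d\hat a^1\neq0$. Choose a bump function $\phi\geq0$ in $D$, and a bundle map $m:\Lambda^+\to\Lambda^-$ supported in $D$ with $m\hat\omega=0$ and $m\omega'=\phi\,d\hat a^1$. Deform $\Lambda^+$ to the graph of $tm$. This keeps $\hat\omega$ self-dual. The $t$-derivative $\dot\omega'$ of $\omega'$ is a closed form on $S^4$ with anti-self-dual part $m\omega'$. By \eqref{eq:residue},
\[
2\pi^2\,\dot\omega'(\hat q)\cdot e_1=-\int\dot\omega'\wedge d\hat a^1=\int\phi\,|d\hat a^1|^2>0.
\]
Hence we may assume that $M\neq0$.

Now take a ball $D$ on which $\hat\omega\neq0$ and the forms $d\hat a^\alpha$ span $\Lambda^-$. Given small two-forms $\gamma^\alpha$ supported in $D$, define one-forms $\dot a^\alpha$ by $\hat\omega\wedge\dot a^\alpha=d\gamma^\alpha$. Then $\hat\omega\wedge d\dot a^\alpha=0$. Change the conformal structure on $D$ by declaring $\Lambda^-$ to be spanned by the forms $d(\hat a^\alpha+\dot a^\alpha)$. The form $\hat\omega$ remains self-dual and the new Green forms are $\hat a^\alpha+\dot a^\alpha$, so $M$ is unchanged.

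If only $\gamma^1$ is non-zero, then $\pi^2h$ changes by
\[
\Bigl(0,\ \int\gamma^1\wedge d\hat a^3,\ -\int\gamma^1\wedge d\hat a^2\Bigr).
\]
The last two entries can be prescribed independently. Using $\gamma^2$ as well, we see that the map $(\gamma^\alpha)\mapsto h$ is a submersion at zero, so its image contains an open set.
\end{proof}

\subsection{Inserting the models}

\begin{prop}[Existence of admissible configurations]\label{prop:exist}
There is an integer $k_0$, equal to $1$ if $b^+(X)=1$, such that for each $k\geq k_0$ there is an admissible configuration $(g,\omega,\bq)$ with $k$ points in which $\omega=\omega_f$ near each $q_j$.
\end{prop}

\begin{proof}
Choose a metric $g$ and a non-zero form $\omega\in\sH_g$. By Darboux's theorem and patching, we may assume that $g$ is Euclidean and $\omega=e_1$ on a coordinate ball $U$. A \emph{site} is a triple $(p,u,h)\in U\times\U(2)\times\mathscr V$. The element $u$ gives rotated coordinates at $p$ in which we still have $\omega=e_1$. For $\omega'\in\sH_g$, let $u\omega'(p)\in\Lambda^+$ be its value at $p$ in those coordinates. The group $\U(2)$ acts on $e_1^\perp$ through all rotations. To a list of $k$ sites we associate
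\begin{gather*}
W_0=\Bigl\{\sigma\in(\Lambda^+)^k:\sum_j\sigma_j\cdot Mu_j\omega'(p_j)=0\text{ for all }\omega'\in\sH_g\Bigr\},\\
J_0(\sigma,\sigma')=\sum_jh_j\cdot(\sigma_j\times\sigma_j').
\end{gather*}

\step1{Conditions (2) and (3) for $(W_0,J_0)$}
Take $l_j=-2h_j$. Since $\sigma_j^{\alpha+1}\times\sigma_j^{\alpha+2}=s_j\sigma_j^\alpha$, we have
\[
\Psi(\sigma)=\sum_j(s_j-2)\,\sigma_j(h_j).
\]
On the region where all $s_j<2$, it follows that $|\Psi|\leq\sum s_j(2-s_j)|h_j|\leq\sum|h_j|$. The value $\sum|h_j|$ is attained exactly on the compact set
\[
T=\{\sigma\in\sC^k:\text{all }s_j=1\text{ and }\sigma_j(h_j)/|h_j|\text{ is independent of }j\}.
\]
In complex coordinates adapted to $e_1$, the form
\[
(|z_1|^2-|z_2|^2)\,e_1+\operatorname{Im}(\bar z_1\bar z_2\,dz_1\wedge dz_2)
\]
is closed and self-dual. By rotating it, we obtain $\beta_j$ such that $h_j\cdot\beta_j$ is a non-degenerate quadratic form. On $T$, the quadratic form in condition (3) is a non-zero multiple of $h_j\cdot\beta_j$.

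So $(W_0,J_0)$ is admissible, with $K$ a small neighborhood of $T$, provided that $T$ meets $W_0^3$ and that the map
\[
\ell:\sC^k\to(\sH_g/\RR\omega)^*\otimes\fg,\qquad\ell(\sigma)(\omega')=\sum_j\sigma_j(Mu_j\omega'(p_j)),
\]
is a submersion along $T$. If $b^+(X)=1$, both requirements hold for any list with $k\geq1$.

\step2{Choice of sites when $b^+(X)>1$}
The derivative of $\ell$ fails to be onto at $\sigma$ exactly when there is a non-zero $v\in(\sH_g/\RR\omega)\otimes\fg$ such that each $\sigma_j$ is a critical point of the function
\begin{equation}\label{eq:linfun}
\sC\ni\sigma\longmapsto\sum_\alpha\sigma^\alpha\cdot Mu_jv^\alpha(p_j).
\end{equation}
Here $v=\sum v^\alpha\bt_\alpha$. Fix $v\neq0$. A closed form that is a pointwise multiple of $e_1$ on $U$ is a constant multiple of $\omega$. Since $M$ is non-zero on $e_1^\perp$, we can therefore choose $(p,u)$ with $Muv(p)\neq0$.

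Under the usual identification $\sC=(\HH\setminus\{0\})/\pm1$, the corresponding function \eqref{eq:linfun} is then a non-zero quadratic form on $\HH$. It is trace-free, because its average over $\SO(3)$ is zero. So its kernel has dimension at most two, and the directions of $\sigma^1$ at its critical points lie on a curve in $S^2$. Choose $h\in\mathscr V$ with direction off this curve. Then no $\sigma$ with $\sigma(h)\in\RR_+\bt_1$ is critical, and the same is true for all nearby $v$.

By compactness of the sphere of such $v$, finitely many sites, say $m$, suffice for all $v\neq0$. Since $\ell$ is equivariant under rotations of $\fg$, it is a submersion along $T$ for any list that contains these $m$ sites.

We build the list from groups of two or three sites. Sites in a group have the same $p$ and $h$, and their elements $u$ differ by rotations of $e_1^\perp$ through the multiples of $\pi$ or of $2\pi/3$, respectively. Every $k\geq k_0:=2m+2$ arises from such a list that contains the $m$ chosen sites. If $\sigma\in T$ is constant on each group, then $\ell(\sigma)=0$ because $Me_1=0$. So $(W_0,J_0)$ is admissible. By Remark \ref{rmk:open}, we may now move the points $p_j$ slightly to make them distinct.

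\step3{Insertion}
In the coordinates of the $j$-th site, replace $(g,\omega)$ on the ball of small radius $\rho$ by the model with invariants $(M,h_j)$, scaled by $\rho$. Call the result $(g_\rho,\omega_\rho)$, and let $q_j$ be the copy of $\hat q$. The metrics $g_\rho$ are uniformly equivalent to $g$. We claim that the data satisfy $W_\rho\to W_0$ and $\rho^2J_\rho\to J_0$ as $\rho\to0$. By Remark \ref{rmk:open}, this proves the proposition.

Let $a^\rho_\sigma$ be $\rho^{-2}$ times the pullback of $\hat a_\sigma$ by $x\mapsto x/\rho$. It has the pole $\varpi_\sigma$ at $q_j$ and converges smoothly to $\bar a_\sigma$ away from $p_j$. Each $\omega'\in\sH_g$ has $g_\rho$-anti-self-dual part of $L^2$ norm $O(\rho^2)$. So there are forms $\omega'_\rho\in\sH_{g_\rho}$ that converge to $\omega'$ in $L^2$, and hence smoothly away from the points $p_j$. For a small fixed sphere $S$ about $p_j$,
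\[
2\pi^2\,\sigma\cdot\omega_\rho'(q_j)=\int_S\omega'_\rho\wedge a^\rho_\sigma\longrightarrow\int_S\omega'\wedge\bar a_\sigma=2\pi^2\,\sigma\cdot Mu_j\omega'(p_j).
\]
For the last equality, shrink $S$ and use \eqref{eq:Mh}. Both $W_0$ and, for small $\rho$, $W_\rho$ have codimension $b^+(X)-1$, the latter because $\omega_\rho(q_j)=0$. Thus $(g_\rho,\omega_\rho,\bq)$ is a configuration and $W_\rho\to W_0$.

By \eqref{eq:hodge}, we may take the Green form for $g_\rho$ to be $\sum\phi_ja^\rho_{\sigma_j}+\gamma$, with fixed cutoff functions $\phi_j$ and $\|\gamma\|_4\leq C|\sigma|$. We have $|\omega_\rho||a^\rho_{\sigma_j}|\leq C|\sigma|(\rho+|x|)^{-3}$, and this has $L^{4/3}$ norm $O(|\log\rho|)$. Scaling in \eqref{eq:Mh} therefore gives $J_\rho=\rho^{-2}J_0+O(|\log\rho|)$ on $W_\rho$, as claimed.
\end{proof}

\section{Construction of a metric without an energy gap}\label{sec:iterate}

\subsection{Prescribing jets of a harmonic form}
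Let $p=(1,0,0,0)$, and let $D\subset\RR^4$ be an open ball whose closure misses the $x^0$-axis. For $\theta\in C_c^\infty(D;\Lambda^-)$, put $\gamma_\theta=2d^*\Delta^{-1}\theta$, where $\Delta^{-1}$ is the Newton potential. Then $d^-\gamma_\theta=\theta$ and $\gamma_\theta=O(|x|^{-3})$. Let $\mathscr J^n$ be the space of $n$-jets of closed self-dual forms at a point. The next lemma is proved by the usual duality argument for Runge approximation.

\begin{lem}[Surjectivity onto jets]\label{lem:runge}
The map that sends $\theta$ to the $n$-jets of $d\gamma_\theta$ at $0$ and $p$ is onto $\mathscr J^n\oplus\mathscr J^n$.
\end{lem}

\begin{proof}
Represent a functional that annihilates the image by a self-dual distribution $\psi$ supported on $\{0,p\}$, and put $a=2d^*\Delta^{-1}\psi$. Then $d^+a=\psi$, and the hypothesis says that $d^-a=0$ on $D$. By analyticity, $da=0$ on $\RR^4\setminus\{0,p\}$, so $a=du$ there. Let $\beta$ be a closed self-dual polynomial form, and let $\phi$ be a cutoff function equal to one near one of the two points and to zero near the other. Then
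\[
\langle\psi,\phi\beta\rangle=\int a\wedge d(\phi\beta)=\int du\wedge d(\phi\beta)=0.
\]
Hence the functional is zero.
\end{proof}

We say that an admissible configuration has \emph{order $n$} if $\omega=\omega_f+O(|x|^n)$ in the chart centered at each $q_j$.

\begin{prop}[The inductive step]\label{prop:step}
Let $(g,\omega,\bq)$ be an admissible configuration of order $n\geq8$ with $k$ points, and let $\delta>0$. Then there is an admissible configuration $(g',\omega',\bq)$ of order $n+1$ such that $\|g'-g\|_{C^{n-5}}<\delta$ and every metric in some $C^0$-neighborhood of $g'$ admits a smooth Yang-Mills connection with $c_2=k$ and $0<\|F_A^+\|_2<\delta$.
\end{prop}

\begin{proof}
For small $\rho>0$, let $q_j'$ be the point $\rho p$ in the chart centered at $q_j$, and let $D_j$ be the ball $\rho D$ in that chart. Note that $\omega_f$ vanishes to fourth order at both $q_j$ and $q_j'$.

\step1{A family of deformations}
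By Lemma \ref{lem:runge}, there is a subspace $\mathscr T\subset C_c^\infty(D;\Lambda^-)$ that maps isomorphically onto $\mathscr J^n\oplus\mathscr J^n$. For $\theta=(\theta_j)\in\mathscr T^k$, consider the exact form
\[
\sum_jd\bigl(\phi_j\,\rho^2(x/\rho)^*\gamma_{\theta_j}\bigr).
\]
Its anti-self-dual part is $\sum\theta_j(x/\rho)$ plus an error supported where some $d\phi_j\neq0$. The error is $O(\rho^4|\theta|)$ in every $C^m$, and we remove it by adding a closed form of the same size. The result is a closed form $\dot\omega_\theta$, linear in $\theta$, that is $g$-self-dual outside the balls $D_j$ and satisfies
\[
\|\dot\omega_\theta\|_{C^m}\leq C_m\rho^{-m}|\theta|.
\]
In the variable $x/\rho$, its coefficients differ from those of $d\gamma_{\theta_j}$ by $O(\rho^4|\theta|)$. So the map from $\theta$ to the $n$-jets of $\dot\omega_\theta$ at all the points $q_j$ and $q_j'$, taken in that variable, is an isomorphism with uniformly bounded inverse.

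Put $\omega_\theta=\omega+\dot\omega_\theta$. On $D_j$ we have $|\omega|\geq c\rho^4$. If $|\theta|\ll\rho^4$, define a metric $g_\theta$ with the same volume form as $g$ as follows. It equals $g$ outside the balls $D_j$. On $D_j$, its bundle $\Lambda^+$ is spanned by $\omega_\theta$ and the $g$-self-dual forms orthogonal to $\omega_\theta$. Then $g_\theta$ is smooth, depends smoothly on $\theta$, makes $\omega_\theta$ self-dual, and satisfies
\[
\|g_\theta-g\|_{C^m}\leq C_m\rho^{-4-m}|\theta|.
\]

\step2{Splitting the degenerate zeros}
In the variable $x/\rho$, the $n$-jets of $\omega_f-\omega$ at $q_j$ and $q_j'$ are $O(\rho^n)$. So there is $\theta_\rho=O(\rho^n)$ such that $\omega_\rho:=\omega_{\theta_\rho}$ has the same $n$-jet as $\omega_f$ at every $q_j$ and $q_j'$. As $\rho\to0$, we have $g_\rho:=g_{\theta_\rho}\to g$ in $C^{n-5}$ and $\omega_\rho\to\omega$ in $C^3$.

We claim that the data of both $(g_\rho,\omega_\rho,\bq)$ and $(g_\rho,\omega_\rho,\bq')$ converge to the data $(W,J)$ of $(g,\omega,\bq)$. We treat $\bq'$; the argument for $\bq$ is the same. Since $g_\rho\to g$ in $C^3$, the spaces $\sH_{g_\rho}$ converge uniformly to $\sH_g$. Since also $\omega_\rho(q_j')=0$, the triple is a configuration for small $\rho$, and $W_\rho\to W$.

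Let $\sigma_\rho\in W_\rho$ converge to $\sigma\in W$, and let $a'$ be the $g$-Green form for $\sigma_\rho$ with poles at $\bq'$. Its $g$-self-dual derivative tends to zero by \eqref{eq:theta}. On $D_j$ we have $|da'|\leq C\rho^{-4}$, so
\[
\|d^{+,g_\rho}a'\|_2\leq o(1)+C\rho^{n-4}\rho^{-4}\rho^2\longrightarrow0.
\]
By \eqref{eq:hodge}, the $g_\rho$-Green form can be taken to differ from $a'$ by $o(1)$ in $L^4$. Finally, $|\omega_\rho|\leq C\dist(\cdot,\bq')^3$ and $|a'|\leq C\dist(\cdot,\bq')^{-3}$ uniformly in $\rho$. Hence the integrals that define $J_\rho$ converge to those that define $J$, which proves the claim.

Fix $\rho$ so small that both configurations are admissible and $\|g_\rho-g\|_{C^{n-5}}<\delta$.

\step3{Unfolding at $\bq'$}
Let $l_j$ and $\beta_j$ be given by the admissibility of $(g_\rho,\omega_\rho,\bq')$. By Step 1, there is an affine family $\theta(\mu,\tau)$, with $\theta(0,0)=\theta_\rho$, that adds $\tau l_j+\mu\beta_j(x-q_j')$ to the $n$-jet of $\omega_\rho$ at $q_j'$ and does not change its $n$-jets at the points $q_j$. Proposition \ref{prop:critical} applies to this family at $\bq'$.

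For small $\mu$ and $\tau$, the configuration $(g_{\theta(\mu,\tau)},\omega_{\theta(\mu,\tau)},\bq)$ is still admissible, has order $n+1$, and obeys the required $C^{n-5}$ bound. Choosing $\mu$ and then $\tau$ as in Proposition \ref{prop:critical} completes the proof.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:counter} and Corollary \ref{cor:spectrum}}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $k=c_2(P)\geq k_0$. Proposition \ref{prop:exist} gives an admissible configuration of order $8$, with metric $g_8$. Apply Proposition \ref{prop:step} repeatedly, with constants $\delta_n\leq2^{-n}$. We obtain metrics $g_{n+1}$ with $\|g_{n+1}-g_n\|_{C^{n-5}}<\delta_n$, and closed $C^0$-balls of metrics $\sU_n$ centered at $g_{n+1}$. Every metric in $\sU_n$ admits a Yang-Mills connection on $P$ with $0<\|F_A^+\|_2<\delta_n$.

At each stage, choose $\delta_n$ so small that $g_{n+1}$ lies in the interior of every earlier ball. The metrics $g_n$ then converge in $C^\infty$ to a metric $g$ that belongs to every $\sU_n$. This gives $g$-Yang-Mills connections $A_n$ on $P$ with $0<\|F_{A_n}^+\|_2<2^{-n}$. By Lemma \ref{lem:sup}, $\|F_{A_n}^+\|_\infty\to0$.
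\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spectrum}]
There is a homomorphism $\SU(2)\to G$ with finite kernel. The induced connections are Yang-Mills, and the norms $\|F_{A_n}^+\|_2$ are multiplied by a fixed positive constant. Now use \eqref{eq:CW}.
\end{proof}

\appendix

\section{Linear analysis for the approximate solutions}\label{app}

We use the notation of Section \ref{ss:approx}, together with $\epsilon$, $\|\cdot\|_*$, and $\sO$ from the proof of Proposition \ref{prop:reduce}. For the instanton $B=B_\sigma$ on $\RR^4$, let
\[
\sK=\{\vartheta:\ \vartheta\in L^4,\ \nabla_B\vartheta\in L^2,\ d_B^*\vartheta=0,\ d_B^+\vartheta=0\}.
\]
This is the familiar eight-dimensional tangent space to the framed moduli space. Indeed, the Weitzenb\"ock formula gives $\vartheta=O(|x|^{-2})$. So $\vartheta$ extends conformally to a harmonic spinor on $S^4$ with values in two copies of the adjoint bundle, and the index and vanishing theorems \cite{AHS} give $\dim\sK=8$.

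The space $\sK$ is spanned by the contractions of $F_B$ with the four translations and the dilation, and by the forms $d_B\bigl(|x|^2(s+|x|^2)^{-1}\xi\bigr)$ for $\xi\in\fg$. These are all $O(|x|^{-3})$. Differentiating the formula for $B_\sigma(\cdot-y)$ shows that each variation $(\dot y,\dot\sigma)$ gives
\begin{equation}\label{eq:tangent}
\dot B=\vartheta+d_B\zeta,\qquad\vartheta\in\sK,\quad\zeta=O(|x|^{-2}),
\end{equation}
and that $(\dot y,\dot\sigma)\mapsto\vartheta$ is an isomorphism onto $\sK$.

Let $\sK_j$ be this space for $B_{\sigma_j}(\cdot-y_j)$, and let a superscript $\lambda$ denote pullback by $x\mapsto(x-q_j)/\lambda$. Define $\Gamma_z\gamma\in\bigoplus_j\sK_j^*$ by
\[
(\Gamma_z\gamma)(\vartheta)=\lambda^{-2}\int(1-\chi)\langle\gamma,\vartheta^\lambda\rangle,\qquad\vartheta\in\sK_j,
\]
the integral being over the $j$-th chart. Then $|\Gamma_z\gamma|\leq C\min(\|\gamma\|_4,\lambda^{-1}\|\gamma\|_2)$. Also, $(\vartheta_j)\mapsto\Gamma_z\sum\phi_j\vartheta_j^\lambda$ is an isomorphism that does not depend on $\tau$. Fix a bump function $\phi_0\geq0$ supported away from the points $q_j$, and put
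\[
V_z=\{\gamma\in W^{1,2}:\ d_{A_z}^*\gamma\in\phi_0\fg,\ \Gamma_z\gamma=0\}.
\]

\begin{lem}[A uniform right inverse]\label{lem:linear}
For small $\tau$, there are an isomorphism $I_z:\sO^\perp\to V_z$ and an operator $S_z:\sO^\perp\to\sO$ that obey \eqref{eq:inverse} with derivatives.
\end{lem}

\begin{proof}
Since $|A_z|\leq C\tau r^{-3}$ on the support of $\chi$, we have, with derivatives,
\begin{equation}\label{eq:almost}
\|d_{A_z}(\chi\xi)\|_{4/3}\leq C\epsilon|\xi|,\qquad\|d_{A_z}v\|_{4/3}\leq C\epsilon\|v\|_2\qquad(\xi\in\fg,\ v\in\sO).
\end{equation}
Consider the operator
\[
\sD_z(\gamma,\xi,v)=\bigl(d_{A_z}^*\gamma+\phi_0\xi,\ d_{A_z}^+\gamma+v,\ \Gamma_z\gamma\bigr)
\]
from $W^{1,2}\oplus\fg\oplus\sO$ to $L^2\oplus L^2\oplus\bigoplus_j\sK_j^*$. The index of $d_{A_z}^*\oplus d_{A_z}^+$ is $8k-3-3b^+(X)$ \cite{AHS}, so $\sD_z$ has index zero. We claim that
\begin{equation}\label{eq:coercive}
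\|\gamma\|_*+|\xi|+\|v\|_2\leq C\|\sD_z(\gamma,\xi,v)\|.
\end{equation}

If not, there is a sequence with $\tau\to0$ and $z$ convergent along which the left-hand side equals one and $\sD_z(\gamma,\xi,v)\to0$. Pairing the first two components with $\chi\xi$ and $v$ and using \eqref{eq:almost} shows that $\xi\to0$ and $v\to0$.

Away from $\bq$, a subsequence of the forms $\gamma$ converges weakly to a $W^{1,2}$ solution of $d^*\gamma=0$ and $d^+\gamma=0$ on $X$. This limit is zero because $b_1(X)=0$. By Rellich's theorem and the $L^4$ bound, $\|\gamma\|_2\to0$. After rescaling at $q_j$, a weak limit of $\gamma$ lies in $\sK_j$ and is annihilated by $\Gamma_z$, so it is zero as well. Since $|F_{A_z}|\leq C\tau(\lambda+r)^{-4}$, Rellich's theorem on the rescaled balls and the $L^4$ bound outside them give $\int|F_{A_z}||\gamma|^2\to0$. The Weitzenb\"ock formula gives
\[
\|\nabla_{A_z}\gamma\|_2^2\leq\|d_{A_z}^*\gamma\|_2^2+2\|d_{A_z}^+\gamma\|_2^2+C\int_X(1+|F_{A_z}|)|\gamma|^2\longrightarrow0.
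\]
By the Kato and Sobolev inequalities, $\|\gamma\|_*\to0$. This contradiction proves \eqref{eq:coercive}.

So $\sD_z$ has a uniformly bounded inverse. The $z$-derivatives of $A_z$ are bounded in $\|\cdot\|_*$, so those of $\sD_z$ and $\sD_z^{-1}$ are uniformly bounded too. For $\theta\in\sO^\perp$, define $I_z\theta$ and $S_z\theta$ by
\[
\sD_z(I_z\theta,\xi,-S_z\theta)=(0,\theta,0).
\]
Then $I_z$ is an isomorphism onto $V_z$. For $v\in\sO$ we have $\langle S_z\theta,v\rangle=\langle I_z\theta,d_{A_z}^*v\rangle$, so \eqref{eq:almost} gives the bound on $S_z$.
\end{proof}

\begin{lem}[Critical points of the reduced energy are Yang-Mills]\label{lem:natural}
Let $\tau$ be small and let $g'$ be any metric. Let $z\mapsto\gamma(z)\in V_z$ be a $C^1$ map with $\|\gamma\|_*+\|\partial_z\gamma\|_*\leq\tau$, and fix $z$. Let $\Lambda$ be the derivative of $\|F^{+,g'}\|_2^2$ at $A=A_z+\gamma(z)$. If $\Lambda$ vanishes on $V_z$ and on all the vectors $\partial_z(A_z+\gamma(z))$, then $\Lambda=0$.
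\end{lem}

\begin{proof}
All norms and adjoints below refer to $g_\tau$. If $\zeta\in W^{2,3}(X;\ad P)\subset C^0$, then $d_A\zeta\in W^{1,2}$, and $\Lambda(d_A\zeta)=0$ by gauge invariance.

\step1{Gauge fixing}
If $\int\phi_0\zeta=0$, then
\begin{equation}\label{eq:poincare}
\|\zeta\|_4\leq C\|d_{A_z}\zeta\|_2.
\end{equation}
Indeed, a sequence violating this, normalized in $L^4$, would converge away from $\bq$ to a constant, which must be zero. It would then tend to zero in $L^2$, and in $L^4$ by the Kato and Sobolev inequalities. As $\|\gamma\|_4\leq\tau$, it follows that $\langle d_A\zeta,d_{A_z}\zeta\rangle\geq\frac12\|d_{A_z}\zeta\|_2^2$ for such $\zeta$.

The form $d_{A_z}^*\gamma$ is smooth and $\gamma\in L^4$. So $d_{A_z}^*d_A:W^{2,3}\to L^3$ is a compact perturbation of the Laplacian. The map
\[
(\zeta,\xi)\longmapsto\Bigl(d_{A_z}^*d_A\zeta+\phi_0\xi,\ \int\phi_0\zeta\Bigr)
\]
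therefore has index zero. It is injective by the preceding inequality, so it is bijective. Thus every $b\in W^{1,2}$ with $d_{A_z}^*b\in L^3$ has a projection
\[
b'=b-d_A\zeta,\qquad d_{A_z}^*b'\in\phi_0\fg,\qquad\int\phi_0\zeta=0,
\]
and $\Lambda(b')=\Lambda(b)$. Pairing the equation with $\zeta$ gives
\begin{equation}\label{eq:proj}
\|d_{A_z}\zeta\|_2^2\leq2\langle b,d_{A_z}\zeta\rangle.
\end{equation}

\step2{The parameter directions}
For a unit tangent vector $\dot z$, let $\vartheta_j$ and $\zeta_j$ be given by \eqref{eq:tangent}, and put
\[
b=\partial_{\dot z}(A_z+\gamma(z))-d_A\sum_j\phi_j\zeta_j^\lambda.
\]
Then $\Lambda(b)=0$. Differentiating the condition $d_{A_z}^*\gamma\in\phi_0\fg$ shows that $d_{A_z}^*b\in L^3$. From the formula for $A_z$ and the decay of $\vartheta_j$ and $\zeta_j$,
\[
\Bigl\|b-\sum_j\phi_j\vartheta_j^\lambda\Bigr\|_2\leq C\tau,\qquad\Bigl\|d_{A_z}^*\sum_j\phi_j\vartheta_j^\lambda\Bigr\|_{4/3}\leq C\tau.
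\]
By \eqref{eq:poincare} and \eqref{eq:proj}, $\|b'-b\|_2\leq C\tau$. Hence
\[
\Gamma_zb'=\Gamma_z\sum_j\phi_j\vartheta_j^\lambda+O(\lambda).
\]
So for small $\tau$, the linear map $\dot z\mapsto\Gamma_zb'$ is an isomorphism onto $\bigoplus_j\sK_j^*$.

Given any smooth one-form, first project it as in Step 1. Then subtract the form $b'$ from Step 2 that has the same image under $\Gamma_z$. Neither operation changes the value of $\Lambda$, and the result lies in $V_z$. So $\Lambda$ vanishes on all smooth forms, and by density on $W^{1,2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKS} N. Aronszajn, A. Krzywicki, and J. Szarski, \emph{A unique continuation theorem for exterior differential forms on Riemannian manifolds}, Ark. Mat. \textbf{4} (1962), 417--453.

\bibitem{AHS} M. F. Atiyah, N. J. Hitchin, and I. M. Singer, \emph{Self-duality in four-dimensional Riemannian geometry}, Proc. Roy. Soc. London Ser. A \textbf{362} (1978), 425--461.

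\bibitem{BH} P. B\'erard and B. Helffer, \emph{A. Stern's analysis of the nodal sets of some families of spherical harmonics revisited}, Monatsh. Math. \textbf{180} (2016), 435--468, arXiv:1407.5564.

\bibitem{BL} J.-P. Bourguignon and H. B. Lawson, Jr., \emph{Stability and isolation phenomena for Yang-Mills fields}, Comm. Math. Phys. \textbf{79} (1981), 189--230.

\bibitem{DW} A. Dayaprema and A. Waldron, \emph{Parabolic gap theorems for the Yang-Mills energy}, arXiv:2412.21050.

\bibitem{Do} S. K. Donaldson, \emph{Connections, cohomology and the intersection forms of $4$-manifolds}, J. Differential Geom. \textbf{24} (1986), 275--341.

\bibitem{DK} S. K. Donaldson and P. B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem{Fe1} P. M. N. Feehan, \emph{Energy gap for Yang-Mills connections, I: Four-dimensional closed Riemannian manifolds}, Adv. Math. \textbf{296} (2016), 55--84, arXiv:1412.4114.

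\bibitem{Fe2} P. M. N. Feehan, \emph{Energy gap for Yang-Mills connections, II: Arbitrary closed Riemannian manifolds}, Adv. Math. \textbf{312} (2017), 547--587, arXiv:1502.00668.

\bibitem{Fe3} P. M. N. Feehan, \emph{Discreteness for energies of Yang-Mills connections over four-dimensional manifolds}, arXiv:1505.06995.

\bibitem{FM} P. M. N. Feehan and M. Maridakis, \emph{{\L}ojasiewicz-Simon gradient inequalities for coupled Yang-Mills energy functions}, Mem. Amer. Math. Soc. \textbf{267} (2020), arXiv:1510.03815.

\bibitem{FU} D. S. Freed and K. K. Uhlenbeck, \emph{Instantons and four-manifolds}, second ed., Springer, 1991.

\bibitem{Ga} M. Gauvrit, \emph{Pohozaev identities and bubbling obstruction for Yang-Mills fields in conformal dimension}, arXiv:2604.21514.

\bibitem{GKS} M. Gursky, C. L. Kelleher, and J. Streets, \emph{A conformally invariant gap theorem in Yang-Mills theory}, Comm. Math. Phys. \textbf{361} (2018), 1155--1167, arXiv:1708.01157.

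\bibitem{Ho} K. Honda, \emph{Local properties of self-dual harmonic $2$-forms on a $4$-manifold}, J. Reine Angew. Math. \textbf{577} (2004), 105--116.

\bibitem{Hu1} T. Huang, \emph{An $L^2$-isolation theorem for Yang-Mills fields on K\"ahler surfaces}, arXiv:1611.05171.

\bibitem{Hu2} T. Huang, \emph{On Yang-Mills connections on compact K\"ahler surfaces}, arXiv:2001.09922.

\bibitem{Le} H. Lewy, \emph{On the minimum number of domains in which the nodal lines of spherical harmonics divide the sphere}, Comm. Partial Differential Equations \textbf{2} (1977), 1233--1244.

\bibitem{LW} Y. Li and Y. Wang, \emph{An example of $\alpha$-harmonic map sequence for which energy identity is not true}, arXiv:1303.2862.

\bibitem{MO} M. Min-Oo, \emph{An $L_2$-isolation theorem for Yang-Mills fields}, Compositio Math. \textbf{47} (1982), 153--163.

\bibitem{Mo} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.

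\bibitem{Pa} T. H. Parker, \emph{Gauge theories on four-dimensional Riemannian manifolds}, Comm. Math. Phys. \textbf{85} (1982), 563--602.

\bibitem{Ru} M. Rupflin, \emph{Low energy levels of harmonic maps into analytic manifolds}, arXiv:2303.00389.

\bibitem{Se} S. Sedlacek, \emph{A direct method for minimizing the Yang-Mills functional over $4$-manifolds}, Comm. Math. Phys. \textbf{86} (1982), 515--527.

\bibitem{Sm} S. Smale, \emph{Diffeomorphisms of the $2$-sphere}, Proc. Amer. Math. Soc. \textbf{10} (1959), 621--626.

\bibitem{TaPath} C. H. Taubes, \emph{Path-connected Yang-Mills moduli spaces}, J. Differential Geom. \textbf{19} (1984), 337--392.

\bibitem{TaInd} C. H. Taubes, \emph{Self-dual connections on $4$-manifolds with indefinite intersection matrix}, J. Differential Geom. \textbf{19} (1984), 517--560.

\bibitem{TaFr} C. H. Taubes, \emph{A framework for Morse theory for the Yang-Mills functional}, Invent. Math. \textbf{94} (1988), 327--402.

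\bibitem{U1} K. K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982), 31--42.

\bibitem{U2} K. K. Uhlenbeck, \emph{Removable singularities in Yang-Mills fields}, Comm. Math. Phys. \textbf{83} (1982), 11--29.

\bibitem{WY} A. Waldron and H. Yin, \emph{The Yang-Mills equation near instanton-anti-instanton configurations}, arXiv:2604.15200.

\bibitem{Yin} H. Yin, \emph{On the blow-up of Yang-Mills fields in dimension four}, preprint, 2023.

\end{thebibliography}

\end{document}
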